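\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumitem}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{claim}[equation]{Claim}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{ques}[equation]{Question}
\newtheorem{prob}[equation]{Problem}
\newtheorem{lemma}{Lemma}
\newtheorem*{ET}{The Erd\H{o}s--Tur\'an Inequality}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{obs}[equation]{Observation}

\newcommand{\ch}{\operatorname{ch}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\bw}{\mathbf{w}}

\title{Choosability of Graphs with Bounded Degree:\\ From Fractional Colourings to List Colourings}
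\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The choice number $\ch(G)$ can exceed the fractional chromatic number $\chi_f(G)$ by an arbitrarily large factor, and the classical bounds on this factor depend on the order of $G$. We prove a bound which depends only on the maximum degree:
\[\ch(G)\leq C\,\chi_f(G)\log^2\left(2+\frac{\Delta(G)}{\chi_f(G)}\right)\]
for an absolute constant $C$. The exponent $2$ cannot be lowered. It follows that every power of a graph satisfies $\ch=O(\chi\log^2\chi)$, and that every graph with no induced $K_{1,r}$ satisfies $\ch=O(\chi_f\log^2r)$. We also show that $G$ is $(a:b)$-choosable with $a/b=(1+o(1))\chi_f(G)$ as soon as $b$ is much larger than $\log^2\Delta(G)$.
\end{abstract}

\section{Introduction}
\label{intro}

Suppose that each vertex $v$ of a graph $G$ is given a list $L(v)$ of colours. A proper colouring in which every vertex receives a member of its own list is said to be \emph{acceptable}, and the \emph{choice number} $\ch(G)$ is the least $\ell$ such that lists of size $\ell$ always admit an acceptable colouring. The \emph{fractional chromatic number} $\chi_f(G)$ is the least real $k$ for which some random stable set contains each vertex with probability at least $1/k$. These parameters satisfy $\chi_f\leq\chi\leq\ch$.\footnote{Graphs are finite and simple, and logarithms are natural. We write $u\sim v$ if $u$ and $v$ are adjacent.}

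It has been known since the work of Vizing~\cite{Vizing} and of Erd\H{o}s, Rubin and Taylor~\cite{ERT} that even bipartite graphs can have arbitrarily large choice number. A good deal of the subject is therefore an attempt to understand what keeps $\ch$ close to $\chi$. One answer is a bound on the number of vertices. Noel's thesis~\cite{Noel} asks how large $\ch$ can be when $|V(G)|$ is bounded by a function of $\chi$, and gives sharp answers up to $3\chi$ vertices. For larger graphs, a theorem of Alon~\cite{Alon} gives the answer up to a constant factor.

However, the conjectures which motivate much of this work concern line graphs, claw-free graphs and squares of graphs. In these classes the order is unrestricted, and it is the \emph{maximum degree} which is bounded in terms of $\chi$. This suggests the following local form of Noel's question.

\begin{ques}
\label{local}
How large can $\ch(G)$ be if $\chi(G)\leq k$ and $\Delta(G)\leq mk$?
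\end{ques}

Colouring greedily gives the bound $mk+1$, and complete multipartite graphs show that the answer is at least of order $k\log m$. We prove that it is at most of order $k\log^2m$. Moreover, the proof only needs a fractional colouring.

\begin{thm}
\label{main}
There is a constant $C$ such that every graph $G$ satisfies
\[\ch(G)\leq C\,\chi_f(G)\log^2\left(2+\frac{\Delta(G)}{\chi_f(G)}\right).\]
\end{thm}

If every vertex asks for many colours, then the logarithms disappear and the ratio becomes asymptotically optimal. A graph is \emph{$(a:b)$-choosable} if, given any lists of size $a$, we can select $b$ colours from each list so that adjacent vertices receive disjoint sets. This requires $a/b\geq\chi_f$.

\begin{thm}
\label{multi}
There is a constant $C$ with the following property. Let $0<\varepsilon<1$ and let $G$ be a graph of maximum degree at most $\Delta$, where $\Delta\geq2$. If $a$ and $b$ are integers with $b\geq C\varepsilon^{-20}\log^2\Delta$ and $a\geq(1+\varepsilon)\chi_f(G)b$, then $G$ is $(a:b)$-choosable.
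\end{thm}

In Section~\ref{background}, we compare these theorems with earlier results. Both are proved in Section~\ref{proof}. The proof has three parts: (a) an eigenvalue argument which assigns to each colour an angle that changes slowly along the edges, (b) a method for using these angles to round a random choice of stable sets, and (c) a way of reducing the degree in step with the number of colour classes. Section~\ref{bigger} contains applications, and Section~\ref{concl} lists some open problems.

\section{Background}
\label{background}

We begin with graphs of bounded order. Noel, Reed and Wu~\cite{NRW} proved Ohba's Conjecture that $\ch=\chi$ for graphs on at most $2\chi+1$ vertices, and Noel, West, Wu and Zhu~\cite{NWWZ} extended this to the bound $\ch\leq\max\{\chi,\lceil(|V|+\chi-1)/3\rceil\}$. Let $K_{m*k}$ be the complete multipartite graph with $k$ parts of size $m$.

\begin{thm}[Alon~\cite{Alon}]
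\label{alon}
For $m,k\geq2$, we have $\ch(K_{m*k})=\Theta(k\log m)$.
\end{thm}

By cutting colour classes into smaller ones, this implies that $\ch=O(\chi\log(2+|V|/\chi))$ for every graph. Theorem~\ref{main} replaces $|V|$ by $\Delta$ and $\chi$ by $\chi_f$, at the price of squaring the logarithm.

Two other classical results relate $\chi_f$ to integral colourings. Lov\'asz~\cite{Lovasz} proved that $\chi\leq(1+\log\alpha)\chi_f$, where $\alpha$ is the stability number. Alon, Tuza and Voigt~\cite{ATV} proved that every graph is $(a:b)$-choosable for some $a$ and $b$ with $a/b=\chi_f$. The factor in the first result, and the value of $b$ supplied by the second, are not bounded in terms of $\Delta$. Theorems~\ref{main} and~\ref{multi} are local counterparts of these results.

\subsection{Partial Results}

Question~\ref{local} has mostly been studied for $k=2$. Alon and Krivelevich~\cite{AK} conjectured that bipartite graphs satisfy $\ch=O(\log\Delta)$. To our knowledge, the best upper bounds in the literature have order $\Delta/\log\Delta$; see Molloy~\cite{Molloy} and Bradshaw, Mohar and Stacho~\cite{BMS}. The conjecture was recently disproved.

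\begin{thm}[Yu and Yu~\cite{YuYu}]
\label{yuyu}
There are bipartite graphs of arbitrarily large maximum degree $\Delta$ with choice number at least $(\log\Delta)^{2-o(1)}$.
\end{thm}

Thus, the exponent $2$ in Theorem~\ref{main} cannot be replaced by any smaller number. Theorems~\ref{alon} and~\ref{yuyu} are used only to discuss sharpness.

It is worth recalling why the usual argument needs a bound on the order. Given a $k$-colouring, hand each colour to a random colour class. A vertex with a long list is very likely to find one of its colours in its own class, and the union bound completes the proof. One cannot substitute the Local Lemma for the union bound, because a single colour may be available for arbitrarily many vertices. Instead, we will allow a colour to belong to different classes in different regions of the graph. The colour is lost on the boundary between two regions, and so we must ensure that no vertex lies on too many boundaries.

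\section{The Proof}
\label{proof}

The proofs of Theorems~\ref{main} and~\ref{multi} rest on three lemmas, which we state now and prove in the following subsections. The first is the heart of the argument. It produces angles which change slowly along every edge, but are spread evenly at every vertex.

\begin{lemma}
\label{angles}
Let $N$ be a positive integer, let $\Lambda\geq3$ and let $b\geq10^{14}N^{20}\log^2\Lambda$. Let $H$ be a graph and $J$ a finite set. For $v\in V(H)$ and $j\in J$, let $w_{v,j}\in[0,1]$, and define $J_v:=\{j:w_{v,j}>0\}$. Suppose that every vertex $v$ satisfies
\[\sum_{j}w_{v,j}\leq b\qquad\text{and}\qquad\sum_{u\sim v}|J_u\cap J_v|\leq\Lambda b.\]
Then there are numbers $y_{v,j}\in[0,\pi]$, for $v\in V(H)$ and $j\in J_v$, such that
\begin{enumerate}[label=\rm{(\alph*)}]
\item $|y_{u,j}-y_{v,j}|\leq3/N$ whenever $u\sim v$ and $j\in J_u\cap J_v$, and
\item $\displaystyle\sum_{n=1}^N\Bigl(\frac1b\sum_{j\in J_v}w_{v,j}\cos(ny_{v,j})\Bigr)^2\leq\frac1{N^2}$ for every vertex $v$.
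\end{enumerate}
\end{lemma}

The next definition describes an object which is assembled from different sources in different regions.

\begin{defn}
A \emph{weighted set} in $G$ is a function $w:V(G)\to[0,1]$, and its \emph{support} is $\supp w:=\{v:w(v)>0\}$. We say that $w$ is a \emph{patchwork} of a family $\mathcal W$ of weighted sets if, on each component of $G[\supp w]$, it agrees with some member of $\mathcal W$.
\end{defn}

Deleting a vertex from a patchwork (that is, setting its weight to zero) leaves a patchwork, and a patchwork of patchworks of $\mathcal W$ is a patchwork of $\mathcal W$. Also, a patchwork of weighted sets with stable supports has a stable support. All of our random weighted sets take only finitely many values.

\begin{lemma}
\label{rounding}
Let $0<\tau\leq1$, $D\geq0$, $\beta>0$ and $\Lambda\geq\max\{3,(D+1)/\tau\}$. For each $c$ in a finite set, let $X_c\subseteq V(G)$ induce a graph of maximum degree at most $D$, and let $\bw_c$ be a random weighted set whose support lies in $X_c$ and whose non-zero weights are at least $\tau$. Suppose that $\sum_c\E\,\bw_c(v)\geq\beta$ for every vertex $v$. Then, for each $c$, there is a patchwork $w_c$ of the possible values of $\bw_c$ such that every vertex $v$ satisfies
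\[\sum_cw_c(v)\geq\left(1-5000\left(\frac{\log^2\Lambda}{\beta}\right)^{1/20}\right)\beta.\]
\end{lemma}

Lemma~\ref{rounding} already implies Theorem~\ref{multi}, and the bound $\ch=O(\chi_f\log^2\Delta)$. To replace $\Delta$ by $\Delta/\chi_f$, we apply it repeatedly to weighted sets of the following kind. Here $K\geq4$ is a constant which will be of order $1+\Delta/\chi_f$.

\begin{defn}
A weighted set $w$ with support $X$ is a \emph{$t$-piece} if $G[X]$ is $t$-colourable and every $v\in X$ satisfies
\[\frac1{2t}\leq w(v)\leq1-\frac{d_X(v)}{Kt},\]
where $d_X(v)$ is the number of neighbours of $v$ in $X$.
\end{defn}

\begin{obs}
\label{pieces}
The support of a $t$-piece induces a graph of maximum degree at most $Kt$. Every patchwork of $t$-pieces is a $t$-piece, since the definition can be checked on each component and is preserved by deleting vertices.
\end{obs}

\begin{lemma}
\label{thin}
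If $t$ is even and $w$ is a $t$-piece, then there is a random $(t/2)$-piece $\bw$, with support contained in $\supp w$, such that $\E\,\bw(v)\geq\frac12\left(1-\frac1t\right)w(v)$ for every vertex $v$.
\end{lemma}

Let us say a few words about the proof of Lemma~\ref{angles}. We record the failure of (b) on the diagonal of a matrix, and the failure of (a) off the diagonal. We then choose the angles to minimize the largest eigenvalue, which bounds every entry at once. A random perturbation of the angles tends to improve (b). If the perturbation is built from the eigenvectors near the top of the spectrum, then it does little harm to (a). The danger is that these same eigenvectors interact with the top one and push its eigenvalue up. But each of them imposes only one linear condition on the perturbation, while it offers one degree of freedom for every index $j$.

Several ingredients have well known ancestors. Repeated halving is used by Alon~\cite{Alon} to prove Theorem~\ref{alon}, and is standard in discrepancy theory~\cite{LSV}. The comparison of constraints with degrees of freedom goes back to Beck and Fiala~\cite{BF}. Averaging a second variation over a family of test directions is a familiar technique in geometry~\cite{Simons}.

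\subsection{Minimizing the Largest Eigenvalue}

\begin{proof}[Proof of Lemma~\ref{angles}]
We may delete every edge $uv$ with $J_u\cap J_v=\emptyset$, and then treat each component separately. So, assume that $H$ is connected and has no such edge. Let $E_j$ be the set of edges $uv$ with $j\in J_u\cap J_v$. Define
\[p:=\frac{\sqrt b}{3000N^5}\qquad\text{and}\qquad\gamma:=\frac{3000N^6}{b}.\]
We will use that
\begin{equation}\label{pbig}p\geq3000N^5\qquad\text{and}\qquad e^{p/N}\geq4\Lambda b^2.\end{equation}
Indeed, the hypothesis on $b$ gives $p\geq3000N^5\log\Lambda$, and so $\log(4\Lambda)\leq p/(1000N)$. It also gives $N^6\leq(b/10^{14})^{3/10}$, whence $p/N\geq5b^{1/5}$, whereas $2\log b\leq4b^{1/5}$.

For now, let the $y_{v,j}$ be arbitrary real numbers. Define
\[m_{v,n}:=\frac1b\sum_{j\in J_v}w_{v,j}\cos(ny_{v,j})\qquad\text{and}\qquad\Phi_v:=\sum_{n=1}^Nm_{v,n}^2.\]
Let $M=M(y)$ be the symmetric matrix indexed by $V(H)$ with diagonal entries $M_{vv}:=\Phi_v$, with
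\[M_{uv}:=e^{-2p/N}\sum_{j\in J_u\cap J_v}\cosh\bigl(p(y_{u,j}-y_{v,j})\bigr)\qquad\text{for }u\sim v,\]
and with all other entries zero. Let $\lambda=\lambda(y)$ be its largest eigenvalue.

Replacing every $y_{v,j}$ by $\arccos(\cos y_{v,j})$ does not change any $\Phi_v$ and does not increase any $|y_{u,j}-y_{v,j}|$. Since $M$ is non-negative, it does not increase $\lambda$. By compactness, it follows that $\lambda$ attains its minimum over \emph{all} real vectors at a vector $y$ with entries in $[0,\pi]$. Fix such a $y$. Our goal is to prove that
\begin{equation}\label{goal}\lambda\leq N^{-2}.\end{equation}
This suffices, because no entry of $M$ exceeds $\lambda$. The diagonal entries give (b), and the others give $e^{p|y_{u,j}-y_{v,j}|}\leq2e^{2p/N}$, which implies (a).

We first record the derivatives of $\Phi_v$. Write $\partial_j$ for the derivative with respect to $y_{v,j}$, taken to be zero if $j\notin J_v$. Primes denote derivatives at $t=0$ along a line $y+t\delta$. We have
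\[\Phi_v''=2\sum_{n=1}^N(m_{v,n}')^2-\frac2b\sum_{n=1}^Nn^2m_{v,n}\sum_{j\in J_v}w_{v,j}\cos(ny_{v,j})\,\delta_{v,j}^2.\]
Using $|m_{v,n}|\leq1$ and $\sum_jw_{v,j}^2\leq b$, we obtain
\begin{equation}\label{derivs}|\partial_j\Phi_v|\leq\frac{2N^2w_{v,j}}b,\qquad\Phi_v''\geq-\frac{2N^3}b\sum_{j\in J_v}\delta_{v,j}^2,\qquad\sum_j\partial_j^2\Phi_v\leq\frac{2N^3}b-2\Phi_v.\end{equation}
For the last of these, note that the second term of $\Phi_v''$, summed over the coordinate directions, equals $-2\sum_nn^2m_{v,n}^2$.

By the Perron--Frobenius Theorem, $\lambda$ is a simple eigenvalue and has a positive unit eigenvector $x$. Define $P:=\lambda I-M$. Let $0=\mu_1<\mu_2\leq\mu_3\leq\cdots$ be the eigenvalues of $P$, with orthonormal eigenvectors $\phi_1=x,\phi_2,\phi_3,\dots$. We use the standard formulas for the derivatives of a simple eigenvalue (see~\cite{Kato}). Since $y$ is a minimizer, they show that every direction $\delta$ satisfies
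\begin{align}
\label{first}\lambda'&=x^TM'x=0,\\
\label{second}\lambda''&=x^TM''x+2\sum_{i\geq2}\frac{(\phi_i^TM'x)^2}{\mu_i}\geq0.
\end{align}

For $f\in\R^{V(H)}$, write $\tilde f_v:=f_v/x_v$. For $uv\in E_j$, let $z_{uv,j}:=y_{u,j}-y_{v,j}$ and
\[c_{uv,j}:=e^{-2p/N}x_ux_v\cosh(pz_{uv,j}),\qquad s_{uv,j}:=e^{-2p/N}x_ux_v\sinh(pz_{uv,j}).\]
Note that $|s_{uv,j}|\leq c_{uv,j}$. For every vector $g$, differentiating $M$ gives
\begin{equation}\label{gMx}g^TM'x=\sum_j\sum_vg_vx_v\,\partial_j\Phi_v\,\delta_{v,j}+p\sum_j\sum_{uv\in E_j}s_{uv,j}(\delta_{u,j}-\delta_{v,j})(\tilde g_u+\tilde g_v).\end{equation}
Next, define
\[\cB_j(f):=\sum_{uv\in E_j}c_{uv,j}(\tilde f_u^2+\tilde f_v^2)\qquad\text{and}\qquad\cD_j(f):=\sum_{uv\in E_j}c_{uv,j}(\tilde f_u-\tilde f_v)^2.\]
The equation $\sum_{u\sim v}M_{uv}x_u=(\lambda-\Phi_v)x_v$ yields the first of the following identities, and subtracting $2\sum_{uv\in E(H)}M_{uv}f_uf_v$ from it yields the second:
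\begin{equation}\label{sums}\sum_j\cB_j(f)=\sum_v(\lambda-\Phi_v)f_v^2\qquad\text{and}\qquad\sum_j\cD_j(f)=f^TPf.\end{equation}

Let $r\geq1$ be the number of indices $i$ with $\mu_i\leq\gamma$, and let $U$ be the span of $\phi_1,\dots,\phi_r$. Our perturbations are drawn from the space $U^J$ of families $\eta=(\eta_j)_{j\in J}$, with $\|\eta\|^2:=\sum_j\|\eta_j\|^2$. To each $\eta$ we associate the direction given by $\delta_{v,j}:=(\eta_j)_v/x_v$ for $j\in J_v$. Using this direction, we define two quadratic forms on $U^J$:
\[R(\eta):=\sum_{i>r}\frac{(\phi_i^TM'x)^2}{\mu_i}\qquad\text{and}\qquad Q(\eta):=x^TM''x+2R(\eta).\]
Differentiating $M$ twice, we see that
\begin{equation}\label{Q}Q(\eta)=\sum_vx_v^2\Phi_v''+2p^2\sum_j\cD_j(\eta_j)+2R(\eta).\end{equation}
For $f\in U$, let $\eta^{f,j}$ be the family whose $j$th member is $f$ and whose other members are zero. We require two claims, whose proofs we postpone.

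\begin{claim}
\label{cheeger}
There are numbers $\sigma_{v,j}\in[0,\gamma]$, with $\sum_j\sigma_{v,j}\leq1/(100N^2)$ for every $v$, such that every $j\in J$ and $f\in\R^{V(H)}$ satisfy
\[\cB_j(f)\leq320N^2\,\cD_j(f)+\sum_v\sigma_{v,j}f_v^2.\]
\end{claim}

\begin{claim}
\label{noise}
If $f\in U$ is a unit vector, then $\displaystyle\sum_jR(\eta^{f,j})\leq\frac{8N^4}{b\gamma}+1284N^2p^2\gamma$.
\end{claim}

Given these claims, we prove (\ref{goal}) by estimating the trace of $Q$ in two ways. The $r$ linear conditions $\phi_i^TM'x=0$, for $1\leq i\leq r$, define a subspace of $U^J$ of codimension at most $r$. On this subspace we have $Q=\lambda''\geq0$ by (\ref{second}). Hence $Q$ has at most $r$ negative eigenvalues. Also, (\ref{derivs}) and (\ref{Q}) show that $Q(\eta)\geq-(2N^3/b)\|\eta\|^2$ for every $\eta$. Therefore,
\begin{equation}\label{lower}\tr Q\geq-\frac{2N^3r}b.\end{equation}

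On the other hand, let $f\in U$ be a unit vector, so that $f^TPf\leq\gamma$. Summing Claim~\ref{cheeger} over $j$ and applying (\ref{sums}), we get
\[\sum_v\Phi_vf_v^2\geq\lambda-320N^2\gamma-\frac1{100N^2}\geq\lambda-\frac1{50N^2}.\]
Combining this with (\ref{derivs}), (\ref{sums}), (\ref{Q}) and Claim~\ref{noise} gives
\begin{align*}
\sum_jQ(\eta^{f,j})&=\sum_vf_v^2\sum_j\partial_j^2\Phi_v+2p^2f^TPf+2\sum_jR(\eta^{f,j})\\
&\leq\frac{2N^3}b-2\lambda+\frac1{25N^2}+\frac{16N^4}{b\gamma}+2570N^2p^2\gamma.
\end{align*}
By our choice of $p$ and $\gamma$, the last two terms add up to $2586/(3000N^2)$. The families $\eta^{\phi_i,j}$, for $i\leq r$ and $j\in J$, form an orthonormal basis of $U^J$. Summing over $i$ and comparing with (\ref{lower}), we conclude that
\[2\lambda\leq\frac{4N^3}b+\frac1{25N^2}+\frac{2586}{3000N^2}<\frac1{N^2}.\]
Thus (\ref{goal}) holds. It remains to prove the two claims.

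\begin{proof}[Proof of Claim~\ref{cheeger}]
Let $d_{v,j}$ be the number of edges of $E_j$ at $v$, and define
\[\sigma_{v,j}:=2e^{-p/N}d_{v,j}+\frac{8\pi N^3w_{v,j}}{pb}.\]
Since $\sum_jd_{v,j}\leq\Lambda b$, it follows from (\ref{pbig}) that
\[\sum_j\sigma_{v,j}\leq\frac1{2b}+\frac{8\pi}{3000N^2}\leq\frac1{100N^2}\qquad\text{and}\qquad\sigma_{v,j}\leq\frac1b\leq\gamma.\]

Now fix $j$ and $f$. We omit the index $j$ from $y$, $z$, $c$ and $s$, and write $\cB$ and $\cD$ for $\cB_j(f)$ and $\cD_j(f)$. Consider the direction with $\delta_{v,j}:=y_v\tilde f_v^2$ for $j\in J_v$ and all other coordinates zero. For $uv\in E_j$, we have
\[2(\delta_{u,j}-\delta_{v,j})=z_{uv}(\tilde f_u^2+\tilde f_v^2)+(y_u+y_v)(\tilde f_u^2-\tilde f_v^2).\]
We substitute this into (\ref{gMx}) with $g=x$, and apply (\ref{first}). Since the angles lie in $[0,\pi]$, we obtain
\begin{align*}
\sum_{uv\in E_j}s_{uv}z_{uv}(\tilde f_u^2+\tilde f_v^2)&\leq\frac\pi p\sum_v|\partial_j\Phi_v|f_v^2+2\pi\sum_{uv\in E_j}c_{uv}|\tilde f_u-\tilde f_v||\tilde f_u+\tilde f_v|\\
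&\leq\frac{2\pi N^2}{pb}\sum_vw_{v,j}f_v^2+2\pi\sqrt{2\cB\cD},
\end{align*}
where the second line uses (\ref{derivs}) and the Cauchy--Schwarz Inequality.

Every term on the left is non-negative. If $|z_{uv}|\geq1/N$, then $s_{uv}z_{uv}\geq c_{uv}\tanh(p/N)/N\geq c_{uv}/(2N)$. If $|z_{uv}|<1/N$, then
\[c_{uv}(\tilde f_u^2+\tilde f_v^2)=c_{uv}(\tilde f_u-\tilde f_v)^2+2e^{-2p/N}\cosh(pz_{uv})f_uf_v\leq c_{uv}(\tilde f_u-\tilde f_v)^2+e^{-p/N}(f_u^2+f_v^2).\]
Adding the contributions of these two kinds of edges gives
\[\cB\leq\cD+\frac12\sum_v\sigma_{v,j}f_v^2+4\pi N\sqrt{2\cB\cD}.\]
The last term is at most $\cB/2+16\pi^2N^2\cD$. As $2+32\pi^2N^2\leq320N^2$, the claim follows.
\end{proof}

\begin{proof}[Proof of Claim~\ref{noise}]
We may assume that $U\neq\R^{V(H)}$, as otherwise $R=0$. Expanding in the eigenvectors of $P$ shows that $R(\eta)$ is the maximum of $(g^TM'x)^2$ over all vectors $g$ which are orthogonal to $U$ and satisfy $g^TPg=1$. For such a $g$, we have $\|g\|^2\leq1/\gamma$ and $\cD_j(g)\leq1$. So, by Claim~\ref{cheeger}, we have $\cB_j(g)\leq321N^2$ for every $j$.

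For $\eta=\eta^{f,j}$, equation (\ref{gMx}) reads
\[g^TM'x=\sum_v\partial_j\Phi_v\,f_vg_v+p\sum_{uv\in E_j}s_{uv,j}(\tilde f_u-\tilde f_v)(\tilde g_u+\tilde g_v).\]
By (\ref{derivs}) and the Cauchy--Schwarz Inequality,
\[|g^TM'x|\leq\frac{2N^2}{b\sqrt\gamma}\Bigl(\sum_vw_{v,j}^2f_v^2\Bigr)^{1/2}+p\sqrt{2\cD_j(f)\cB_j(g)}.\]
Consequently,
\[R(\eta^{f,j})\leq\frac{8N^4}{b^2\gamma}\sum_vw_{v,j}^2f_v^2+1284N^2p^2\,\cD_j(f).\]
We sum over $j$, using $\sum_jw_{v,j}^2\leq b$ and $\sum_j\cD_j(f)\leq\gamma$, to obtain the claim.
\end{proof}

This completes the proof of Lemma~\ref{angles}.
\end{proof}

\subsection{Building the Patchworks}

To pass from condition (b) of Lemma~\ref{angles} to a count of angles, we use a classical inequality. It is usually stated for a sequence of points, and the weighted form follows by repeating points and taking a limit.

\begin{ET}[see {\cite[Chapter 1]{Montgomery}}]
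Let $\nu$ be a non-negative measure on $\R/2\pi\mathbb Z$ with finite support and total mass $W$. For every closed arc $I$ and positive integer $N$,
\[\left|\nu(I)-\frac{|I|}{2\pi}W\right|\leq\frac W{N+1}+3\sum_{n=1}^N\frac1n\left|\int e^{int}\,d\nu(t)\right|.\]
\end{ET}

The next proposition merges many pairs of weighted sets at once, and every vertex keeps almost half of its weight.

\begin{prop}
\label{merge}
Let $\tau$, $D$ and $\Lambda$ be as in Lemma~\ref{rounding}, let $N\geq2$ be an integer, and let $b\geq10^{14}N^{20}\log^2\Lambda$. For each $j$ in a finite set $J$, let $w_j^1$ and $w_j^2$ be weighted sets in $G$ whose non-zero weights are at least $\tau$, and whose supports together induce a graph of maximum degree at most $D$. Suppose that $W(v):=\sum_j(w_j^1(v)+w_j^2(v))\leq b$ for every $v$. Then there are patchworks $w_j$ of $\{w_j^1,w_j^2\}$ such that every vertex $v$ satisfies
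\[\sum_jw_j(v)\geq\frac{W(v)}2-\frac{12b}N.\]
\end{prop}

\begin{proof}
Let $H$ be the bipartite graph on $V(G)\times\{1,2\}$ in which $(u,1)\sim(v,2)$ if $u=v$ or $uv\in E(G)$. Give $(v,i)$ the weight $w_j^i(v)$ at index $j$. Each vertex of $H$ has positive weight at no more than $b/\tau$ indices, and shares each of them with at most $D+1$ neighbours. So, Lemma~\ref{angles} applies. With the resulting angles, define
\begin{align*}
Y_j^1&:=\{v\in\supp w_j^1:y_{(v,1),j}\leq\pi/2-2/N\},\\
Y_j^2&:=\{v\in\supp w_j^2:y_{(v,2),j}\geq\pi/2+2/N\}.
\end{align*}
By condition (a), these sets are disjoint and no edge of $G$ joins them. Thus, we obtain a patchwork $w_j$ by following $w_j^i$ on $Y_j^i$ and assigning weight zero elsewhere.

Fix $v$ and $i$, and let $W_i:=\sum_jw_j^i(v)\leq b$. For each $j$ with $w_j^i(v)>0$, place a mass of $w_j^i(v)/2$ at each of $y_{(v,i),j}$ and $-y_{(v,i),j}$. This defines a measure $\nu$ of total mass $W_i$. By condition (b) and the Cauchy--Schwarz Inequality,
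\[\sum_{n=1}^N\frac1n\left|\int e^{int}\,d\nu(t)\right|\leq\frac{\pi}{\sqrt6}\cdot\frac bN.\]
The sum of $w_j^i(v)$ over those $j$ with $v\in Y_j^i$ is the measure of a closed arc of length $\pi-4/N$, centred at $0$ if $i=1$ and at $\pi$ if $i=2$. By the Erd\H{o}s--Tur\'an Inequality, it is at least
\[\frac{W_i}2-\left(\frac2\pi+1+\frac{3\pi}{\sqrt6}\right)\frac bN\geq\frac{W_i}2-\frac{6b}N.\]
Adding the bounds for $i=1$ and $i=2$ completes the proof.
\end{proof}

To prove Lemma~\ref{rounding}, we replace each $\bw_c$ by a long list of its values, and merge these in pairs until one remains. The number of rounds is unbounded. However, the errors form a geometric series which is dominated by the last round.

\begin{proof}[Proof of Lemma~\ref{rounding}]
Let $\kappa:=(\log^2\Lambda/\beta)^{1/20}$. We may assume that $\kappa<1/5000$, since otherwise each $w_c$ can be taken to be zero. Note that $1/\beta\leq\kappa$.

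If $h_0$ is large enough, then for each $c$ we can choose $2^{h_0}$ values of $\bw_c$, with repetition, so that the total weight of each vertex in all of the chosen sets is at least $2^{h_0}(\beta-1)$. Define $\beta_{h_0}:=\beta-1$ and, for $1\leq h\leq h_0$,
\[N_h:=\left\lfloor\frac{2^{h/20}}{6\kappa}\right\rfloor\geq\frac{2^{h/20}}{7\kappa}\qquad\text{and}\qquad\beta_{h-1}:=\beta_h-2^{-h}-\frac{24\beta}{N_h}.\]
We show, for $h=h_0,\dots,0$ in turn, that there are $2^h$ patchworks of the values of each $\bw_c$ in which every vertex has total weight at least $2^h\beta_h$. This holds for $h=h_0$.

Suppose that it holds for some $h\geq1$, and let $b:=2^h\beta$. If a vertex has total weight greater than $b$, then delete it from the patchworks, one at a time, until this is no longer so. Every vertex now has total weight between $2^h\beta_h-1$ and $b$. For each $c$, arrange the $2^h$ patchworks in pairs. Their supports lie in $X_c$ and their non-zero weights are at least $\tau$. Since $6^{20}>10^{14}$, we have $b\geq10^{14}N_h^{20}\log^2\Lambda$. We apply Proposition~\ref{merge} to all of the pairs together. This leaves $2^{h-1}$ patchworks for each $c$, and every vertex has total weight at least
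\[\frac{2^h\beta_h-1}2-\frac{12b}{N_h}=2^{h-1}\beta_{h-1},\]
as required. Finally, since $\sum_{h\geq1}2^{-h/20}<29$, we have
\[\beta_0\geq\beta-2-24\cdot7\cdot29\,\kappa\beta\geq(1-5000\kappa)\beta.\qedhere\]
\end{proof}

\subsection{Discarding Half of the Colour Classes}

\begin{proof}[Proof of Lemma~\ref{thin}]
Let $X:=\supp w$ and fix a partition of $X$ into $t$ stable sets, some of which may be empty. Choose $t/2$ of them uniformly at random, and let $Y$ be their union. For $v\in Y$, define
\[\rho(v):=1-\frac{d_Y(v)}{Kt/2}.\]
Set $\bw(v):=\rho(v)$ if $v\in Y$ and $\rho(v)\geq1/t$, and $\bw(v):=0$ otherwise. Then $\bw$ is a $(t/2)$-piece, and $\bw(v)\geq\rho(v)-1/t$ for all $v\in Y$.

Let $v\in X$ and $\xi:=d_X(v)/(Kt)$. We have $v\in Y$ with probability $1/2$. Given this, each neighbour of $v$ in $X$ belongs to $Y$ with probability $(t/2-1)/(t-1)$. Hence,
\[\E\,[\bw(v)\mid v\in Y]\geq1-\xi\,\frac{t-2}{t-1}-\frac1t\geq(1-\xi)\left(1-\frac1t\right)\geq\left(1-\frac1t\right)w(v).\qedhere\]
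\end{proof}

\subsection{Final Arguments}

In both of the remaining proofs, we let $k:=\chi_f(G)$ and let $\mathbf S$ be a random stable set which contains each vertex with probability at least $1/k$. Given a list assignment $L$, let $V_c$ be the set of vertices for which the colour $c$ is available.

\begin{proof}[Proof of Theorem~\ref{multi}]
Suppose that every list has size $a$. Let $\bw_c$ be the indicator function of $\mathbf S\cap V_c$. We apply Lemma~\ref{rounding} with $X_c=V_c$, $D=\Delta$, $\tau=1$, $\Lambda=\Delta+1$ and $\beta=(1+\varepsilon)b\leq a/k$. If $C$ is large enough, then $5000(\log^2\Lambda/\beta)^{1/20}\leq\varepsilon/2$. Each resulting patchwork $w_c$ is the indicator function of a stable subset of $V_c$, and every vertex lies in at least $(1-\varepsilon/2)(1+\varepsilon)b\geq b$ of these subsets.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Define $K:=4+4\Delta(G)/k$ and $T:=C_0\log^2K$, where $C_0$ is an absolute constant to be chosen shortly. Since $\log K\leq3\log(2+\Delta(G)/k)$, it suffices to find an acceptable colouring when every list has size at least $48kT$.

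Throughout, $s$ and $t$ denote powers of two. Define
\[\varepsilon_t:=5000\left(\frac{\log^2(5Kt^2)}{tT}\right)^{1/20}.\]
As $K\geq4$, we have $\log(5Kt^2)\leq3(1+\log t)\log K$. Thus, we can choose $C_0$ so that $\sum_t\varepsilon_t\leq1/2$. Let $t_0$ be the power of two with $k/2<t_0\leq k$ and, for $t\leq t_0$, define
\[\beta_t:=8tT\prod_{t<s\leq t_0}\left(1-\frac1s\right)(1-\varepsilon_s).\]
We have $\prod_{s\geq2}(1-1/s)\geq1/4$ and $\prod_s(1-\varepsilon_s)\geq1/2$, and so $\beta_t\geq tT$.

We prove, for $t=t_0,t_0/2,\dots,1$ in turn, that there are $t$-pieces $w_c$ such that
\begin{equation}\label{invariant}\supp w_c\subseteq V_c\text{ for every }c,\qquad\text{and}\qquad\sum_cw_c(v)\geq(1-\varepsilon_t)\beta_t\text{ for every }v.\end{equation}
For this, it is enough to find sets $X_c\subseteq V_c$ inducing graphs of maximum degree at most $2Kt$, and random $t$-pieces $\bw_c$ with support in $X_c$, such that $\sum_c\E\,\bw_c(v)\geq\beta_t$ for every $v$. Indeed, Lemma~\ref{rounding} then applies with $D=2Kt$, $\tau=1/(2t)$ and $\Lambda=5Kt^2$, and the resulting patchworks are $t$-pieces by Observation~\ref{pieces}.

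First, let $t=t_0$. Let $\mathbf Z$ be the union of $t_0$ independent copies of $\mathbf S$. Define $X_c:=V_c$, and let $\bw_c$ be $1/2$ on $\mathbf Z\cap V_c$ and zero elsewhere. Since $\Delta(G)\leq Kt_0/2$, this is a $t_0$-piece, and the degree condition on $X_c$ holds. Each vertex belongs to $\mathbf Z$ with probability at least $1-e^{-t_0/k}>1/3$. Therefore,
\[\sum_c\E\,\bw_c(v)\geq\frac{48kT}6\geq\beta_{t_0}.\]

Next, let $t<t_0$ and suppose that $w_c$ are $2t$-pieces which satisfy (\ref{invariant}) with $2t$ in place of $t$. Define $X_c:=\supp w_c$, which induces a graph of maximum degree at most $2Kt$. Let $\bw_c$ be the random $t$-piece obtained from $w_c$ by Lemma~\ref{thin}. Then
\[\sum_c\E\,\bw_c(v)\geq\frac12\left(1-\frac1{2t}\right)(1-\varepsilon_{2t})\beta_{2t}=\beta_t.\]

So, (\ref{invariant}) holds for $t=1$. The supports of these $1$-pieces are stable sets, and they cover $V(G)$. We obtain an acceptable colouring by giving each vertex $v$ any colour $c$ for which $w_c(v)>0$.
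\end{proof}

\section{The Bigger Picture}
\label{bigger}

We now return to the classes of graphs mentioned in the introduction. Kostochka and Woodall~\cite{KW} conjectured that every square of a graph satisfies $\ch=\chi$, and this was disproved by Kim and Park~\cite{KP}. The trivial upper bound for squares is quadratic in $\chi$, and Noel asked whether it can be improved to $o(\chi^2)$; see~\cite{KPRY}. Kosar, Petrickova, Reiniger and Yeager~\cite{KPRY} showed that, for each $r\geq2$, the choice number of an $r$th power can be of order at least $\chi\log\chi$, and is always less than $\chi^3$. Their lower bound is correct up to one logarithmic factor.

\begin{cor}
There is a constant $C$ such that, for every $r\geq2$ and every graph $G$ with at least one edge,
\[\ch(G^r)\leq C\,\chi(G^r)\log^2\chi(G^r).\]
\end{cor}

\begin{proof}
Let $q:=\lfloor r/2\rfloor$. Every ball of radius $q$ in $G$ is a clique of $G^r$, and so has at most $\chi_f(G^r)$ vertices. Since $r\leq3q$, it follows that $\Delta(G^r)\leq\chi_f(G^r)^3$. Now apply Theorem~\ref{main}.
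\end{proof}

Gravier and Maffray~\cite{GM} conjectured that $\ch=\chi$ for graphs with no induced $K_{1,3}$. If we instead exclude $K_{1,r}$, then greedy colouring loses a factor of order $r$. The true loss is exponentially smaller.

\begin{cor}
\label{stars}
There is a constant $C$ such that, for $r\geq3$, every graph $G$ with no induced $K_{1,r}$ satisfies $\ch(G)\leq C\,\chi_f(G)\log^2r$.
\end{cor}

\begin{proof}
A stable set contains at most $r-1$ neighbours of any vertex. Taking expectations gives $\Delta(G)\leq(r-1)\chi_f(G)$, and the result follows from Theorem~\ref{main}.
\end{proof}

The graphs $K_{(r-1)*k}$ show that a factor of order $\log r$ is needed for every $k\geq2$. The line graph of a hypergraph with edges of size at most $r$ has no induced $K_{1,r+1}$. So, Corollary~\ref{stars} also shows that the list chromatic index of such a hypergraph is within a factor $O(\log^2r)$ of its fractional chromatic index, with no assumption on the codegrees.

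Finally, Theorem~\ref{main} appears to be new even when all of the lists are equal.

\begin{cor}
Every graph satisfies $\chi=O\bigl(\chi_f\log^2(2+\Delta/\chi_f)\bigr)$.
\end{cor}

\section{Conclusion}
\label{concl}

We have made no attempt to optimize the constants, which are very large. In particular, Theorem~\ref{main} has no bearing on exact statements such as the List Colouring Conjecture. We close with three directions for further work.

For Question~\ref{local}, the answer now lies between the orders $k\log m$ and $k\log^2m$. By Theorem~\ref{yuyu}, the upper bound has the right exponent when $k=2$.

\begin{ques}
Is $\ch(G)=O(k\log m)$ whenever $\chi(G)\leq k$, $\Delta(G)\leq mk$ and $k$ is sufficiently large in terms of $m\geq2$?
\end{ques}

\begin{prob}
Determine the order of the largest value of $\chi/\chi_f$ among graphs of maximum degree $\Delta$.
\end{prob}

The proof of Lemma~\ref{angles} selects a global minimizer, but it uses only the conditions (\ref{first}) and (\ref{second}) and the fact that the angles are bounded.

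\begin{ques}
Given a fractional colouring and lists of the size required by Theorem~\ref{main}, can an acceptable colouring be found in polynomial time?
\end{ques}

\end{document}
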